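# Tight Bounds for Frequency Moment Sketches

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many linear measurements of a vector in $\mathbb R^n$ are needed to estimate its $p$-th frequency moment within a factor $1\pm\epsilon$ with probability $1-\delta$. For every fixed $p>2$ and all $\epsilon,\delta\le 1/3$, the answer is
$$\Theta\Bigl(\min\bigl\{n,\ n^{1-2/p}\bigl(\epsilon^{-2}\log(1/\delta)+\epsilon^{-4/p}\log^{2/p}(1/\delta)\log n\bigr)\bigr\}\Bigr).$$
This closes the gap left by Ganguly and Woodruff. We also obtain matching bounds that are uniform as $p\to2$, answering a question of Andoni, Nguyen, Polyanskiy and Wu. For constant $\epsilon$ and $\delta$, the uniform answer is $\Theta(n^{1-2/p}\min\{\log n,\,n^{1-2/p}\})$. Multiplying our bounds by the word size gives the space complexity, in bits, of arbitrary turnstile algorithms on streams of polynomial length.

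## 1 Introduction

In a turnstile stream, a vector $x\in\mathbb R^n$ starts at zero and receives updates $(i,v)$, each of which adds $v$ to $x_i$. Estimating the moment $F_p(x)=\sum_i|x_i|^p$ in small space has been a central problem since the work of Alon, Matias and Szegedy [AMS99].

The standard tool is a *linear sketch*: a random matrix $S\in\mathbb R^{r\times n}$, together with a measurable decoder that computes an estimate $\hat F$ from $S$ and $Sx$. The number of rows $r$ is the *sketching dimension*. The sketch is an *$(\epsilon,\delta)$-approximation* if $\Pr[|\hat F-F_p(x)|>\epsilon F_p(x)]\le\delta$ for every $x$.

For $p>2$, Indyk and Woodruff [IW05] first achieved the correct power $n^{1-2/p}$. Table 1 lists the sharpest later results. The best bounds are those of Ganguly and Woodruff [GW18]. They match for constant $\epsilon$, but in general their second terms differ by a factor $\epsilon^{-2/p}$.

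| Reference | Type | Dimension divided by $n^{1-2/p}$ | Range of $\delta$ |
|---|---|---|---|
| [Gan15] | upper | $\epsilon^{-2}L+\epsilon^{-4/p}L\log n$ | all |
| [GW18] | upper | $\epsilon^{-2}L+\epsilon^{-4/p}L^{2/p}\log n$ | $\delta\ge2^{-n^c}$ |
| [ANPW13] | lower | $\log n$ | constant |
| [LW13] | lower | $\epsilon^{-2}$ | constant |
| [GW18] | lower | $\epsilon^{-2}L+\epsilon^{-2/p}L^{2/p}\log n$ | $\delta\ge2^{-n^c}$ |
| **This paper** | **both** | $\epsilon^{-2}L+\epsilon^{-4/p}L^{2/p}\log n$ | all |

*Table 1. Bounds for fixed $p>2$, with $L=\log(1/\delta)$. All dimensions are capped at $n$.*

These results treat $p$ as a constant. Andoni, Nguyen, Polyanskiy and Wu [ANPW13, Section 3] asked for tight bounds when $p=2+o(1)$.

For algorithms that need not be linear, the strongest lower bound is due to Jiang, Liu and Yu [JLY26], who build on [GLW+25]. They show that streams of length $M$ require a number of bits of order $\log M$ times the lower bound of [GW18]. Their result assumes $M\ge\mathrm{poly}(n/\delta)$ and $\delta>2^{-n^c}$, and it inherits the gap in $\epsilon$.

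### 1.1 Our Contributions

Fix $p_0\ge2$. All implied constants, and the constants $c,C>0$, depend only on $p_0$. Logarithms are natural. Put
$$L=\log\frac1\delta,\qquad k=\frac L{\epsilon^2},\qquad \eta=1-\frac2p,\qquad D=n^\eta,\qquad \Delta=\Bigl(\frac nk\Bigr)^{\eta},$$
$$R=\min\bigl\{n,\ Dk+\Delta k\min\{\log n,\Delta\}\bigr\}.$$

**Theorem 1.** *For $2\le p\le p_0$, $n\ge2$ and $0<\epsilon,\delta\le1/3$, the optimal sketching dimension for $(\epsilon,\delta)$-approximating $F_p$ is $\Theta(R)$.*

Note that $\Delta k=n^{1-2/p}k^{2/p}$. If $p>2$ is fixed and $Dk\le n$, then $\Delta\ge n^{\eta^2}$, so Theorem 1 gives the last row of Table 1. If $\epsilon$ and $\delta$ are constant, it gives $\Theta(D\min\{\log n,D\})$, which answers the question of [ANPW13].

Our second result concerns streams of at most $M$ integer updates, each of magnitude at most $M$. Space is the number of bits kept between updates. Computation and random bits are free.

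**Theorem 2.** *For the same $p,\epsilon,\delta$, all sufficiently large $n$, and $M\ge n^{30}$, the optimal space of a one-pass turnstile algorithm that $(\epsilon,\delta)$-approximates $F_p$ is $\Theta(R\log M)$ bits.*

We do not determine the behavior as $p\to\infty$. We also make no attempt to match the fast update time of [GW18], and some of our matrices are dense.

Theorem 1 is trivial for bounded $n$, so we assume throughout that $n$ is large. We often use that $R$ changes by only a constant factor when $k$ does.

#### 1.1.1 Overview of Upper Bound

For fixed $p$ and $\delta\ge2^{-n^c}$, the upper bound is the one stated in [GW18]. We give a different algorithm that covers the whole range.

**Flattening.** A Gaussian sketch reveals all $n$ coordinates in independent Gaussian noise, up to a small Euclidean error. We use it once to cut down the large coordinates, leaving a flat residual. The removed part of $F_p$ is estimated using complex noise and the mean value property. Complex noise was used for such debiasing in [KNPW11, GW18].

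**The residual.** We scale the coordinates by Pareto variables, as in precision sampling [AKO11, And17], and estimate the rate of large jumps. We remove the bias by antithetic multilevel Monte Carlo [Gil08, GS14]. A different telescoping estimator for $F_p$ appears in [WXZ26].

When $p$ is very close to $2$, we instead write $|t|^p$ on $[-1,1]$ as a difference of two Lévy exponents. This step uses the cosine estimator of [KNW10] and the connection between Lévy exponents and sketches developed in [PW24].

#### 1.1.2 Overview of Lower Bounds

**Counting spikes.** As in [ANPW13, LW13, GW18], the input is Gaussian noise plus spikes. The instance in [GW18] asks whether about $L$ spikes are present. Ours asks whether their Poisson rate is about $k$ or is larger by a factor $1+\Theta(\epsilon)$. The sketch must then detect a constant fraction of the spikes. Near $p=2$, we spread their heights over about $1/(p-2)$ scales.

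**Many weak spikes.** The $\chi^2$-divergence used in earlier work is too large here. If $S$ sums disjoint blocks of coordinates, that divergence is dominated by the rare event that many spikes share a block. Our main tool, Lemma 7, bounds the relative entropy by a sum over *pairs* of possible spikes.

**Bits.** We follow the Fourier method of [JLY26], which extends [HLY19]. Our version uses a band-limited rounding to extract a real sketch directly, and its stream length does not depend on $\delta$.

## 2 Our Lower Bounds

For use in Theorem 2, we require correctness only on
$$\mathcal X=\{x:\ \|x\|_p\ge1,\ \|x\|_2\le n^2\}.$$

**Theorem 3.** *Let $\epsilon\le1/2$ and $\delta\le1/64$. A sketch that $(\epsilon,\delta)$-approximates $F_p$ on $\mathcal X$ has $\Omega(R)$ rows.*

This implies the lower bound of Theorem 1, since a constant number of repetitions reduces the failure probability from $1/3$ to $1/64$. Fix such a sketch, with $r$ rows. The lemmas in this section are proved in Appendix C.

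Call distributions $\alpha,\beta$ on $\mathbb R^n$ *separated* if, for some $t>0$,
$$\Pr_\alpha[x\in\mathcal X,\ F_p(x)\le t]\ge\tfrac34,\qquad \Pr_\beta[x\in\mathcal X,\ F_p(x)>(1+4\epsilon)t]\ge1-\delta.$$
Write $S\alpha$ for the law of $Sx$ when $x\sim\alpha$, and $\mathrm{KL}$ for relative entropy.

**Lemma 4.** *If $\alpha,\beta$ are separated, then some matrix $S$ with at most $r$ rows, all orthonormal, satisfies $\mathrm{KL}(S\alpha\|S\beta)\ge L/4$.*

The first term of $R$ comes from the one-spike instance of [LW13, GW18].

**Lemma 5.** $r=\Omega(\min\{n,Dk\})$.

We turn to the second term. Let $C_1$ be a large constant. If $k>\sqrt n$ or $\Delta<2C_1$, then $\Delta^2k=O(Dk)$ and Lemma 5 suffices. So assume $k\le\sqrt n$ and $\Delta\ge2C_1$. In particular, $p>2$.

**The hard distributions.** Put $J=\lceil1/(p-2)\rceil$ and $A=(n/(C_1k))^{1/p}$. For $0\le j<J$, define heights and rates
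$$a_j=2^{-j}A,\qquad \rho_j=\frac1{Ja_j^p}.$$
Since $j(p-2)\le1$, we have $a_j^{p-2}\ge\Delta/(2C_1)\ge1$. Thus
$$a_j\ge1,\qquad \sum_j\rho_ja_j^p=1,\qquad \rho_ja_j^2\le\omega:=\frac{2C_1}{J\Delta}\le\frac1J.\tag{1}$$

Form a random vector $X_\theta$ by adding each spike $\pm a_je_i$ an independent $\mathrm{Poisson}(\theta\rho_j/2)$ number of times. Let $g\sim N(0,I_n)$ be independent of the spikes, and let $\gamma=C_2\epsilon$.

**Case 1:** $\alpha$ is the law of $g+X_1$.

**Case 2:** $\beta$ is the law of $g+X_{1+\gamma}$.

**Lemma 6.** *For suitable constants $C_1,C_2$, these distributions are separated.*

**Lemma 7.** *Let $\mu$ be a finite measure of finite support on $\mathbb R^d$. Let $U=\sum_uN_uu$, where the $N_u\sim\mathrm{Poisson}(\mu(u))$ are independent. If $g\sim N(0,I_d)$ is independent of $U$, then*
$$\mathrm{KL}(g\,\|\,g+U)\le\sum_{u,u'}\mu(u)\mu(u')\,\langle u,u'\rangle\, e^{\langle u,u'\rangle}.$$

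**Proof of Theorem 3.** Take $S$ from Lemma 4, with columns $S_i$. Since $S^TS$ is a projection of rank at most $r$,
$$\sum_i\|S_i\|_2^2=\sum_{i,i'}\langle S_i,S_{i'}\rangle^2\le r.\tag{2}$$
Put $\lambda=1+\frac12\log(1/\omega)$. Call a pair $(i,j)$ *weak* if $a_j^2\|S_i\|_2^2\le\lambda$, and *strong* otherwise. Split $X_\theta=X_\theta^{\rm w}+X_\theta^{\rm s}$ accordingly. The two sketches are distributed as the independent sums
$$Sg+SX_1^{\rm w}+SX_1^{\rm s}\qquad\text{and}\qquad (Sg+SX_\gamma^{\rm w})+SX_1^{\rm w}+SX_{1+\gamma}^{\rm s}.$$
By data processing,
$$\mathrm{KL}(S\alpha\|S\beta)\le \mathrm{KL}(X_1^{\rm s}\|X^{\rm s}_{1+\gamma})+\mathrm{KL}(Sg\|Sg+SX_\gamma^{\rm w}).\tag{3}$$

*Strong spikes.* The relative entropy of $\mathrm{Poisson}(\rho)$ with respect to $\mathrm{Poisson}((1+\gamma)\rho)$ is $\rho(\gamma-\log(1+\gamma))\le\rho\gamma^2/2$. For each $i$, (1) and a geometric series give
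$$\sum_{j:\,(i,j)\text{ strong}}\rho_j\le\omega\sum_{j:\,(i,j)\text{ strong}}a_j^{-2}\le\frac{4\omega\|S_i\|_2^2}{3\lambda}.$$
By (2), the first term in (3) is at most $\gamma^2r\omega/\lambda$.

*Weak spikes.* Apply Lemma 7 with mass $\gamma\rho_j/2$ on each of $\pm a_jS_i$, for weak $(i,j)$. This measure is symmetric, and $z=\langle u,u'\rangle$ satisfies $|z|\le\lambda$ on its support. We may therefore replace $ze^z$ by
$$z\sinh z\le z^2+e^\lambda z^4/6.$$
For each $i$, (1) gives
$$\sum_j\rho_ja_j^2\le J\omega,\qquad \sum_{j:\,(i,j)\text{ weak}}\rho_ja_j^4\|S_i\|_2^2\le\tfrac43\omega\lambda.$$
Also $\langle S_i,S_{i'}\rangle^4\le\langle S_i,S_{i'}\rangle^2\|S_i\|_2^2\|S_{i'}\|_2^2$. By (2), the second term in (3) is at most $\gamma^2r(J^2\omega^2+\omega^2\lambda^2e^\lambda)$.

Our choice of $\lambda$ gives $\omega\lambda^3e^\lambda=O(1)$. Hence
$$L/4\le C\epsilon^2r\,(J^2\omega^2+\omega/\lambda).$$
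Finally, $J\omega=2C_1/\Delta$ and $\lambda\ge c\log\Delta$, while
$$J\log\Delta\ge\frac{\log(n/k)}p\ge\frac{\log n}{2p}.$$
Thus $\omega/\lambda=O(1/(\Delta\log n))$, and $r=\Omega(k\min\{\Delta^2,\Delta\log n\})$. ∎

## 3 Algorithm

If $R=n$, we store $x$. So assume $R<n$, which implies $Dk<n$ and $\epsilon>n^{-1/2}$. It suffices to achieve relative error $O(\epsilon)$ with probability $1-O(\delta)$.

There are two parameter regimes. Let $C_0$ be a large constant, and round all row counts up.

- **Case A:** $\Delta\ge\log n$ or $D\ge\log^2n$. Put $B=\Delta k$ and $m=C_0(Dk+\Delta k\log n)$.
- **Case B:** $\Delta<\log n$ and $D<\log^2n$. Put $B=Dk/\log n$ and $m=C_0Dk$.

In both cases,
$$m\ge C_0Dk,\qquad m\ge C_0B\log n,\qquad m=O(R).\tag{4}$$
For the last bound in Case A, note that $\Delta<\log n$ forces $\Delta\log n\le D$.

### 3.1 Estimating $F_p$

The groups of rows below are independent of one another.

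*Normalization.* With $O(L)$ Gaussian rows, the decoder recognizes $x=0$ and otherwise learns $\|x\|_2^2$ within a factor $2$, with probability $1-\delta$. It can rescale all other measurements. We therefore assume
$$B/2\le\|x\|_2^2\le B.$$
By Hölder's inequality, $F:=F_p(x)\ge(B/(2D))^{p/2}$.

*Flattening.* Store $Gx$, where $G$ is an $m\times n$ standard Gaussian matrix. Compute
$$w=G^TGx/m,\qquad \sigma=\|Gx\|_2/m,\qquad H=\{i:|w_i|>1/2\},\qquad s_i=\operatorname{sgn}w_i.$$
Set $\tilde x_i=w_i-s_i/2$ for $i\in H$, and $\tilde x_i=0$ otherwise. The *residual* is $v=x-\tilde x$. By linearity, the decoder can turn any measurement of $x$ into the same measurement of $v$.

*The heavy part.* Let $\Pi$ be the nearest-point projection of $\mathbb C$ onto the disk $|z-1/2|\le1/4$. Using principal powers, define
$$\phi_i(z)=(|\tilde x_i|+z)^p-z^p,\qquad \Phi(z_1,\dots,z_n)=\sum_{i\in H}\operatorname{Re}\phi_i(\Pi(s_iz_i)).$$
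Obtain $w',\sigma'$ from a second Gaussian sketch with $m$ rows. Draw a fresh $g''\sim N(0,I_n)$ and put
$$\hat F^{\rm heavy}=\Phi(w'-\tilde x+\mathrm i\sigma'g'').$$

*The output.* Sections 3.3 and 3.4 define an estimate $\hat F^{\rm res}$ from measurements of $v$. The algorithm returns $\hat F^{\rm heavy}+\hat F^{\rm res}$.

### 3.2 Analysis

Lemmas 8–11 are proved in Appendix A. Their implied constants do not depend on $C_0$. Put $b=\sqrt{BL/m}$. By (4),
$$b^2\le B,\qquad b\le\epsilon\sqrt{B/D}\le2\epsilon\|x\|_p.\tag{5}$$

**Lemma 8.** *We can write $w=x+\sigma g+e$, where $g\sim N(0,I_n)$ is independent of $\sigma$. With probability $1-O(\delta)$, we have $\sigma^2\le2B/m$ and $\|e\|_2=O(b)$.*

When $\delta$ is very small, some coordinates of $w$ may be inaccurate. The next lemma treats them as a sparse perturbation of the input.

**Lemma 9.** *With probability $1-O(\delta)$, there is a vector $x^*$ with $\|x^*-w\|_\infty\le1/8$ such that $x^*-x$ has Euclidean norm $O(b)$ and $O(b^2)$ nonzero coordinates.*

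Fix a matrix $G$ for which this holds, and put $v^*=x^*-\tilde x$. For $i\in H$, we have $s_iv_i^*\in[3/8,5/8]$ and $|x_i^*|=|\tilde x_i|+|v_i^*|$. For $i\notin H$, we have $v_i^*=x_i^*\in[-5/8,5/8]$. Together with (5), this gives
$$\|v^*\|_\infty\le1,\qquad \|v^*\|_2^2=O(B),\qquad F_p(v^*)=O(F),\tag{6}$$
$$\Phi(v^*)+F_p(v^*)=F_p(x^*)=(1\pm O(\epsilon))F.\tag{7}$$

**Lemma 10.** *With probability $1-O(\delta)$, $\hat F^{\rm heavy}=\Phi(v^*)\pm O(\epsilon F)$.*

It remains to estimate $F_p(v^*)$ within $O(\epsilon F)$, given measurements of $v=v^*+(x-x^*)$.

### 3.3 Analysis for the case $\Delta\ge\log n$ or $D\ge\log^2 n$

Here $D\ge\log n$, so $p>2$. Also $B/D=k^{2/p}$, so $F=\Omega(k)$.

Let $\theta$ be a symmetric random variable with $\Pr[|\theta|>y]=y^{-p}$ for $y\ge1$. A *row of rate $\rho$* has independent entries, each a sum of $\mathrm{Poisson}(\rho)$ independent copies of $\theta$.

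Fix an even $C^2$ function $h:\mathbb R\to[0,1]$ that is $0$ on $[-1,1]$ and $1$ outside $[-2,2]$. Put $c_h=\mathbf Eh(\theta)\ge2^{-p}$ and
$$\Gamma(y,y')=h(y)+h(y')-\tfrac12h(y+y')-\tfrac12h(y-y').$$
With $C_3$ a large constant, the parameters for this subsection are
$$V=B/\eta,\qquad \lambda=C_3\log(e\Delta/\eta),\qquad \rho_\ell=\frac{2^{-\ell}}{\lambda V},\qquad J=\lceil\log_2(1/\epsilon)\rceil.$$
Let $\kappa=1$ if $p\le3$, and $\kappa=\Delta$ if $p>3$. One *repetition* consists of:

- $N_0=\lceil\epsilon^{-2}\lambda\Delta/\eta\rceil$ rows of rate $\rho_0$, with measurements $Y_{0,a}$;
- for each $1\le\ell\le J$, a further $N_\ell=\lceil\epsilon^{-2}(2^{-\ell/2}\Delta/\eta+\kappa J)\rceil$ pairs of rows of rate $\rho_\ell$, with measurements $Y_{\ell,a},Y'_{\ell,a}$.

It returns
$$\frac1{c_h}\left[\frac1{\rho_0N_0}\sum_ah(Y_{0,a})+\sum_{\ell=1}^J\frac1{2\rho_\ell N_\ell}\sum_a\Gamma(Y_{\ell,a},Y'_{\ell,a})\right].\tag{8}$$

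**Lemma 11.** *A repetition has $r_0=O(\epsilon^{-2}(D+\Delta\log n))$ rows. Applied to $v^*$, it returns $F_p(v^*)\pm O(\epsilon F)$ with probability at least $0.9$.*

A repetition gives the same answer on $v$ and $v^*$ unless one of its rows is nonzero on the support of $x-x^*$. Since $\rho_0\le1/B$, this has probability
$$O(r_0\rho_0b^2)=O(r_0L/m)=O(1/C_0),$$
which is at most $0.1$ for large $C_0$. Let $\hat F^{\rm res}$ be the median of $O(L)$ independent repetitions applied to $v$. It uses $O(R)$ rows and equals $F_p(v^*)\pm O(\epsilon F)$ with probability $1-\delta$.

### 3.4 Analysis for the case $\Delta<\log n$ and $D<\log^2 n$

Here $\eta<2\log\log n/\log n$, so $p\le3$ and $(\log n)^{p/2-1}=O(1)$. Since $p/2-1\ge\eta$,
$$B/F\le CD(k/\log n)^{1-p/2}=O(Dk^{-\eta})=O(\Delta).\tag{9}$$

Pólya's criterion states that an even continuous function that equals $1$ at zero, is convex on $(0,\infty)$, and tends to zero is a characteristic function [Fel71]. So for $2<p\le3$, there is a symmetric random variable $T$ with $\mathbf E\cos(tT)=(1-|t|^{p-2})_+$. Put
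$$\psi(t)=\mathbf E\,\frac{1-\cos(tT)}{T^2}.$$
For $p=2$, put $\psi=0$. In both cases $0\le\psi(t)\le t^2/2$, and $e^{-\psi/B}$ is a characteristic function by the Lévy–Khintchine formula.

Define $f(t)=p(p-1)(t^2/2-\psi(t))$. Then $f(0)=f'(0)=0$ and $f''(t)=p(p-1)\min\{|t|,1\}^{p-2}$. Hence $f(t)=|t|^p$ on $[-1,1]$, and $|f'(t)|\le p|t|^{p-1}$ everywhere. By Hölder's inequality, (5) and (6),
$$\Bigl|\sum_if(v_i)-F_p(v^*)\Bigr|\le p\bigl(\|v^*\|_p+\|v-v^*\|_p\bigr)^{p-1}\|v-v^*\|_p=O(\epsilon F).$$

For each of the two functions $\Psi(t)=t^2/2$ and $\Psi(t)=\psi(t)$, take $C\Delta^2k$ rows whose entries are independent with characteristic function $e^{-\Psi/B}$. A resulting measurement $Y$ of $v$ satisfies
$$\mathbf E\cos Y=\exp\Bigl(-\frac1B\sum_i\Psi(v_i)\Bigr)\ge c,$$
because $\|v\|_2^2=O(B)$. By Hoeffding's inequality, the average of the cosines has error $O(\epsilon/\Delta)$, and at most $c/2$, with probability $1-\delta$.

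Thus $-B$ times the logarithm of this average estimates $\sum_i\Psi(v_i)$ within $O(\epsilon B/\Delta)$. By (9), this error is $O(\epsilon F)$. Let $\hat F^{\rm res}$ be $p(p-1)$ times the difference of the two estimates. It equals $F_p(v^*)\pm O(\epsilon F)$ and uses $O(\Delta^2k)=O(R)$ rows.

Combining either case with (7) and Lemma 10 proves the following, and completes Theorem 1.

**Theorem 12.** *For $2\le p\le p_0$ and $0<\epsilon,\delta\le1/3$, there is a sketch of dimension $O(R)$ that $(\epsilon,\delta)$-approximates $F_p$.*

## A Proofs for our Algorithm

A *compound Poisson* variable with finite intensity $\mu$ is the sum of the points of a Poisson process with intensity $\mu$.

**Fact 13** (Rosenthal [Ros70]; Fuk–Nagaev [Nag79]). *Let $Y$ be compound Poisson with symmetric intensity $\mu$ on $\mathbb R$, and let $M_q=\int|u|^q\,d\mu$. For $2\le q\le2p_0$ and $t>0$,*
$$\mathbf E|Y|^q\le C(M_q+M_2^{q/2}),\qquad \Pr[|Y|>t]\le CM_qt^{-q}+2e^{-ct^2/M_2}.$$

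The cited inequalities concern sums of independent centered variables. These forms follow by the Poisson limit theorem.

We also use Gaussian concentration: a $K$-Lipschitz function of a standard Gaussian vector is within $K\sqrt{2L}$ of its mean with probability at least $1-2\delta$.

**Proof of Lemma 8.** Let $u=x/\|x\|_2$, and let $g_0$ be an independent standard normal variable. Since $G(I-uu^T)$ is independent of $Gu$, the vector
$$g=\frac{(I-uu^T)G^TGx}{\|Gx\|_2}+g_0u$$
is standard Gaussian and independent of $Gx$. Decomposing $w$ along $u$ and $u^\perp$ gives $w=x+\sigma g+e$, where
$$e=\bigl(\|Gu\|_2^2/m-1\bigr)x-\sigma g_0u.$$
With probability $1-O(\delta)$, we have $|g_0|=O(\sqrt L)$ and $\|Gu\|_2^2/m=1\pm O(\sqrt{L/m})\le2$. Both claimed bounds follow. ∎

On this event, $\sigma\sqrt L=O(b)$ and, by (4), $\sigma^2\le2/(C_0\log n)$.

**Proof of Lemma 9.** Let $E=\{i:|w_i-x_i|>1/8\}$. Set $x_i^*=w_i$ on $E$, and $x_i^*=x_i$ elsewhere. For $i\in E$,
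$$|w_i-x_i|\le2(|w_i-x_i|-\tfrac1{16})\le2(\sigma|g_i|-\tfrac1{16})_++2|e_i|.$$
Condition on a value of $\sigma$ with $\sigma^2\le2B/m$. The Euclidean norm of the vector $((\sigma|g_i|-\frac1{16})_+)_i$ is $\sigma$-Lipschitz in $g$. For large $C_0$, its mean square is at most
$$n\sigma^2\,\mathbf E\bigl[g_1^2\,\mathbf 1\{|g_1|>1/(16\sigma)\}\bigr]\le\sigma^2.$$
So this norm is $O(\sigma\sqrt L)=O(b)$ with probability $1-2\delta$. Lemma 8 now gives $\|x^*-x\|_2=O(b)$, and $|E|\le64\|x^*-x\|_2^2$. ∎

**Proof of Lemma 10.** For $i\in H$, we have $|x_i^*|\ge|\tilde x_i|+3/8$. Hence $|\phi_i|\le C|x_i^*|^p$ and $|\phi_i'|\le C|x_i^*|^{p-1}$ on the disk. Since $\Pi$ is a contraction and $2p-2\ge p$, the Lipschitz constant of $\Phi$ is at most
$$C\Bigl(\sum_i|x_i^*|^{2p-2}\Bigr)^{1/2}=O(\|x\|_p^{p-1}).$$

Apply Lemma 8 to the second sketch. The argument of $\Phi$ becomes
$$v^*+\sigma'\zeta+(x-x^*+e'),\qquad\text{where }\zeta=g'+\mathrm ig''.$$
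The term in parentheses has norm $O(b)$ with probability $1-O(\delta)$. By (5), removing it changes $\Phi$ by $O(\epsilon F)$.

Now condition on $\sigma'$ with $\sigma'^2\le2B/m$. By Gaussian concentration and (5), $\Phi(v^*+\sigma'\zeta)$ is within $O(\epsilon F)$ of its mean with probability $1-2\delta$.

To compute that mean, condition the $i$-th summand on $|\zeta_i|$. The point $s_i(v_i^*+\sigma'\zeta_i)$ is uniform on a circle centered at $s_iv_i^*$. If $\sigma'|\zeta_i|\le1/8$, this circle lies in the disk. The mean value property then gives conditional expectation exactly $\phi_i(s_iv_i^*)$.

The remaining event has probability $e^{-1/(128\sigma'^2)}\le1/n\le\epsilon$. The total bias is therefore at most $C\epsilon\sum_i|x_i^*|^p=O(\epsilon F)$. ∎

**Proof of Lemma 11.** *Number of rows.* We have $r_0=O(\epsilon^{-2}(\lambda\Delta/\eta+\kappa J^2))$. Since $D\ge\log n$, we get $1/\eta=\log n/\log D\le D$. Thus $\lambda=O(\log D)=O(\eta\log n)$, and $\lambda\Delta/\eta=O(\Delta\log n)$.

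If $p\le3$, then $\kappa J^2=O(\log^2n)=O(D+\Delta\log n)$ by the definition of Case A. If $p>3$, then $J^2=O(k^{1/3})=O(k^\eta)$, so $\kappa J^2=O(D)$.

*One row.* A row of rate $\rho$ applied to $v^*$ gives a compound Poisson variable $Y_\rho$ with intensity $\rho\mu$. Here $\mu$ is the sum of the laws of the variables $v_i^*\theta$, so
$$\mu(|u|>y)=\sum_i\min\{1,|v_i^*|^py^{-p}\}.$$
Since $\|v^*\|_\infty\le1$, the measure $\mu$ agrees on $|u|>1$ with $F_p(v^*)$ times the law of $\theta$. Hence
$$\int h\,d\mu=c_hF_p(v^*),\qquad \mu(|u|>1)=O(F).$$
Also $\int u^2d\mu=\|v^*\|_2^2/\eta=O(V)$. Integrating the tail formula gives
$$\int_{|u|\le1}|u|^{p+1}d\mu=O(F),\qquad \int_{|u|\le1}u^4d\mu\le4\sum_i|v_i^*|^{\min\{p,3\}}=O(\kappa F).$$
For $p>3$, the last step uses $\|v^*\|_2^2=O(\Delta k)$ and $k=O(F)$.

Let $\rho\le\rho_0$. A jump of magnitude greater than $1$ occurs with probability $O(\rho F)$. Applying Fact 13 with $q=p+1$ to the other jumps gives
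$$\Pr[|Y_\rho|>1/2]\le C\rho F+2e^{-c/(\rho V)}=O(\rho F).\tag{10}$$
Indeed, $z=1/(\rho V)\ge\lambda$, so $e^{-cz}\le\eta/(\Delta z)=\rho k$ when $C_3$ is large.

A symmetric compound Poisson variable has second moment $M_2$ and fourth moment $3M_2^2+M_4$. Separating the large jumps again, we obtain
$$\mathbf EY_\rho^2=O(\rho V),\qquad \mathbf E\min\{Y_\rho^4,1\}=O(\rho^2V^2+\rho\kappa F).\tag{11}$$

*A pair of rows.* The function $\Gamma$ is symmetric in its arguments. Suppose $|y'|\le|y|$. Then $\Gamma(y,y')=0$ if $|y|\le1/2$. In all cases, Taylor's theorem gives $|\Gamma(y,y')|\le C\min\{y'^2,1\}$. For independent $Y_\rho,Y_\rho'$, it follows from (10) and (11) that
$$\mathbf E|\Gamma|=O(\rho^2FV),\qquad \mathbf E\Gamma^2=O\bigl(\rho^2F(\rho V^2+\kappa F)\bigr).\tag{12}$$

*Bias.* Let $U(\rho)=\mathbf Eh(Y_\rho)/\rho$. Both $Y_\rho+Y_\rho'$ and $Y_\rho-Y_\rho'$ have the law of $Y_{2\rho}$. Therefore
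$$\mathbf E\Gamma/(2\rho)=U(\rho)-U(2\rho),$$
and the bracket in (8) has mean $U(\rho_J)$.

Since $\mu$ is finite, $h$ is bounded and $h(0)=0$, we have $U(\rho)\to\int h\,d\mu$ as $\rho\to0$. By (12), the bias is at most $\sum_{\ell>J}O(\rho_\ell VF)=O(\epsilon F)$.

*Variance.* We have $V=k\Delta/\eta=O(F\Delta/\eta)$. By (10), level $0$ contributes $O(F\lambda V/N_0)=O(\epsilon^2F^2)$. By (12), level $\ell\ge1$ contributes
$$O\bigl(F^2(2^{-\ell}\Delta/\eta+\kappa)/N_\ell\bigr)=O\bigl(\epsilon^2F^2(2^{-\ell/2}+1/J)\bigr).$$
These terms sum to $O(\epsilon^2F^2)$, and Chebyshev's inequality finishes the proof. ∎

## B Extending the Bounds from Measurements to Bits

### B.1 The upper bound in Theorem 2

Take an $(\epsilon/2,\delta/4)$-sketch from Theorem 12 and make its rows orthonormal. Round its entries to multiples of $M^{-4}$, obtaining $\tilde S$. Since $\|x\|_1\le M^2$, we can maintain $\tilde Sx$ exactly in $O(R\log M)$ bits. Moreover, $\|\tilde Sx-Sx\|_2\le\sqrt n/M^2$.

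At the end, compute a median of the decoder's output on a sample from $N(\tilde Sx,M^{-2}I)$. Return this value, or return $0$ if it is below $1/2$.

The sample is within total variation distance $o(1)$ of $S(x+g/M)$, where $g\sim N(0,I_n)$. By Markov's inequality, except with probability $\delta$ over the sketch, the decoder succeeds on $x+g/M$ with conditional probability at least $3/4$.

With probability $1-o(1)$, we have $\|g/M\|_p\le n/M$. If $R<n$, then $\epsilon>n^{-1/2}$, so $F_p(x+g/M)=(1\pm\epsilon/4)F_p(x)$ for nonzero integer $x$. For $x=0$, this moment is $o(1)$. In both cases the returned value is correct. If $R=n$, we simply store $x$. ∎

### B.2 The lower bound in Theorem 2

**Lemma 14.** *Let $1/n\le\epsilon\le1/3$ and $M\ge n^{30}$. An $s$-bit $(\epsilon,\delta)$-approximation algorithm yields a sketch with $O((s+1)/\log M)$ rows that $(3\epsilon/2,20\delta)$-approximates $F_p$ on $\mathcal X$.*

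To deduce the lower bound, raise $\epsilon$ to $1/n$ if it is smaller, which leaves $R=n$. Reduce the failure probability to $\delta^{10}$ by a constant number of repetitions. Then apply Lemma 14 and Theorem 3.

**Proof.** Put $Q=\lfloor M^{1/15}\rfloor\ge n^2$, $T=Q^5$ and $W=Q^8$. A *block* is an integer vector presented as $n$ updates in coordinate order.

*Conditioning on the states.* Feed the algorithm $T$ independent blocks $X_1,\dots,X_T$. Each is the nearest integer vector to $Wg$, where $g$ is standard Gaussian conditioned on $\|g\|_2\le2\sqrt n$. That conditioning event has probability at least $3/4$.

Fix the algorithm's random bits, and record its state after each block. Given this sequence of states, the blocks remain independent. The law $\mu_t$ of $X_t$ is its original law conditioned on an event of some probability $q_t$, and the sequence has probability $\prod_tq_t$.

There are at most $2^{sT}$ sequences. So with probability at least $1/2$,
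$$\prod_tq_t\ge2^{-(s+1)T}.\tag{13}$$
The randomness of our sketch consists of the random bits and the state sequence, conditioned on (13).

*The sketching matrix.* Write $\hat\mu_t(\xi)=\mathbf E_{X\sim\mu_t}e^{\mathrm i\langle\xi,X\rangle}$, and let
$$\Lambda=\Bigl\{\xi\in[-Q^{-2},Q^{-2}]^n:\ \prod_t|\hat\mu_t(\xi)|\ge e^{-Q}\Bigr\}.$$
Choose a maximal sequence $\xi_1,\dots,\xi_d\in\Lambda$ in which each vector is at distance at least $1/W$ from the span of its predecessors. Every point of $\Lambda$ is then within $1/W$ of their span $\mathcal V$. The rows of our sketch are an orthonormal basis of $\mathcal V$.

We bound $d$. Since $d\le n$, we have $\sum_t\sum_j(1-|\hat\mu_t(\xi_j)|)\le nQ$. By averaging and (13), some $t$ satisfies both
$$q_t\ge2^{-3(s+1)}\qquad\text{and}\qquad\sum_j(1-|\hat\mu_t(\xi_j)|)\le3n/Q^4.$$
Put $\vartheta_j=\arg\hat\mu_t(\xi_j)$. The last sum equals $\mathbf E_{\mu_t}\sum_j(1-\cos(\langle\xi_j,X\rangle-\vartheta_j))$. By Markov's inequality, with $\mu_t$-probability at least $1/2$, every $\langle\xi_j,X\rangle$ is within $1/Q$ of $\vartheta_j$ modulo $2\pi$.

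Rounding changes each inner product by at most $n/Q^2\le1/Q$. So on this event every $W\langle\xi_j,g\rangle$ is within $2/Q$ of $\vartheta_j$ modulo $2\pi$.

For unconditioned $g$, each $W\langle\xi_j,g\rangle$ is Gaussian with variance at least $1$ given its predecessors. Its conditional density modulo $2\pi$ is therefore at most $1$. It follows that
$$q_t/2\le\tfrac43(4/Q)^d,$$
and so $d=O((s+1)/\log M)$.

*The last block.* Consider the Fejér kernel
$$K(u)=\frac1{2\pi}\int(1-Q^2|\xi|)_+\,e^{\mathrm i\xi u}\,d\xi=\frac{Q^2(1-\cos(u/Q^2))}{\pi u^2}.$$
By Poisson summation, $\sum_{a\in\mathbb Z}K(a-u)=1$ for every real $u$. Given $y\in\mathbb R^n$, draw $z\in\mathbb Z^n$ with probability $\prod_iK(z_i-y_i)$. Then $\|z-y\|_\infty\le Q^4$ with probability $1-O(n/Q^2)$.

Let $\nu_y$ be the law of $z-\sum_tX_t$ given the states. Appending this block makes the final vector equal to $z$. We have
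$$\nu_y(a)=(2\pi)^{-n}\int\prod_i(1-Q^2|\xi_i|)_+\;e^{\mathrm i\langle\xi,a-y\rangle}\prod_t\hat\mu_t(\xi)\,d\xi.$$

Let $\|y\|_2\le Q^7$, and let $y'$ be the projection of $y$ onto $\mathcal V$. We claim that
$$|\nu_y(\mathcal A)-\nu_{y'}(\mathcal A)|=o(1)\quad\text{for all }\mathcal A\subseteq\{-M,\dots,M\}^n.\tag{14}$$
Define $f(y)$ by restricting the integral to $\Lambda$ and summing over $a\in\mathcal A$. Uniformly over all $y\in\mathbb R^n$,
$$|f(y)-\nu_y(\mathcal A)|\le(2M+1)^ne^{-Q}=o(1).$$
In particular, $|f|\le2$ everywhere.

For $\xi\in\Lambda$, we have $|\langle\xi,y-y'\rangle|\le Q^7/W=1/Q$. Thus $\tau\mapsto f(y'+\tau(y-y'))$ is the Fourier transform of a finite complex measure on $[-1/Q,1/Q]$. Bernstein's inequality [Boa54] bounds the derivative of such a function by $1/Q$ times its supremum. Hence $|f(y)-f(y')|\le2/Q$, which proves (14).

*The decoder.* For $x\in\mathcal X$, put $y=Q^6x$. The sketch determines $y'$. The decoder considers the algorithm's output when it starts from the last recorded state and reads a block drawn from $\nu_{y'}$. Blocks outside $[-M,M]^n$ count as output $0$. It returns $Q^{-6p}$ times a median of this output.

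Suppose $\|z-y\|_\infty\le Q^4$. Then the full stream has $n(T+1)\le M$ updates, each of magnitude at most $Q^{15}\le M$. Moreover, $F_p(z)=(1\pm O(1/Q))F_p(y)$. The probability that $z$ satisfies this condition and the algorithm fails is at most $\delta$ before conditioning on (13), and at most $2\delta$ afterwards.

By Markov's inequality, except with probability $20\delta$ over the sketch, this probability is at most $1/10$ given the sketch. In that case, the legal last blocks that produce an output in $(1\pm3\epsilon/2)F_p(y)$ have $\nu_y$-measure at least $9/10-o(1)$. By (14), their $\nu_{y'}$-measure exceeds $1/2$. The median therefore lies in this interval. ∎

## C Proofs for our Lower Bounds

### C.1 Preliminaries

Let $Z$ be a sum of independent nonnegative variables whose second moments sum to at most $\Sigma$. Then
$$\Pr[Z\ge\mathbf EZ+t]\le\Sigma/t^2,\qquad \Pr[Z\le\mathbf EZ-t]\le e^{-t^2/(2\Sigma)}.\tag{15}$$
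The first bound is Chebyshev's inequality. The second follows from Chernoff's method and $e^{-z}\le1-z+z^2/2$ for $z\ge0$.

Each of our hard distributions lies in $\mathcal X$ with probability $1-e^{-\Omega(n)}$. Indeed, given the spikes, all coordinates are smaller than $1$ in magnitude with probability at most $0.7^n$. Also, except with probability $e^{-\Omega(n)}$, we have $\|g\|_2\le n$ and there are $O(n)$ spikes, each of height $O(\sqrt n)$.

**Proof of Lemma 4.** We have $(1-\epsilon)(1+4\epsilon)\ge1+\epsilon$. So the event $\hat F\le(1+\epsilon)t$ has probability at least $1/2$ under $\alpha$ and at most $2\delta$ under $\beta$. Data processing gives
$$\mathbf E_S\,\mathrm{KL}(S\alpha\|S\beta)\ge\tfrac12\log\frac1{2\delta}-\log2\ge L/4.$$
Choose an $S$ attaining at least this value. Replacing its rows by an orthonormal basis of their span preserves the relative entropy. ∎

### C.2 The $\Omega(\min\{n,Dk\})$ lower bound

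**Proof of Lemma 5.** We may assume $k\le c_0n^{2/p}$ for a small constant $c_0$. Otherwise, increase $\epsilon$ and $\delta$ until equality holds, and the bound below becomes $\Omega(n)$.

Let $I$ be uniform in $[n]$, and let $\gamma=C\epsilon$. Take $\alpha$ and $\beta$ to be the laws of
$$g+n^{1/p}e_I\qquad\text{and}\qquad g+(1+\gamma)n^{1/p}e_I.$$
We have $|g_I|\le\epsilon n^{1/p}$ except with probability $2e^{-L/(2c_0)}$. The other coordinates contribute a sum with mean $m_0=O(n)$, to which (15) applies with $\Sigma=O(n)$.

Since $\epsilon^2n\ge L/c_0$, for small $c_0$ we obtain:

- under $\alpha$, with probability at least $3/4$, both $x\in\mathcal X$ and $F_p(x)\le(1+\epsilon)^pn+m_0+\epsilon n$;
- under $\beta$, with probability at least $1-\delta$, both $x\in\mathcal X$ and $F_p(x)\ge(1+\gamma-\epsilon)^pn+m_0-\epsilon n$.

For large $C$, the distributions are therefore separated. Lemma 4, convexity of relative entropy, and (2) give
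$$\frac L4\le\frac1n\sum_i\frac{\gamma^2n^{2/p}\|S_i\|_2^2}2\le\frac{\gamma^2r}{2D}.$$
Thus $r=\Omega(Dk)$. ∎

### C.3 The hard distributions

**Proof of Lemma 6.** Let $m_\theta$ be the $p$-th absolute moment of one coordinate of $g+X_\theta$. By (1) and Fact 13, $m_1$ is at most a constant independent of $C_1$.

For $p\ge2$,
$$\tfrac12(|a+a'|^p+|a-a'|^p)\ge|a|^p+|a'|^p.$$
Write $X_{1+\gamma}=X_1+X_\gamma$ with independent summands, and apply this inequality to the random sign of each extra spike. We obtain
$$m_{1+\gamma}\ge m_1+\gamma\sum_j\rho_ja_j^p=m_1+\gamma.$$
Choose $C_2$, independently of $C_1$, so that $m_1+\gamma-\epsilon>(1+4\epsilon)(m_1+\epsilon)$.

Since $\sum_j\rho_ja_j^{2p}\le A^p$, Fact 13 bounds the $2p$-th moment of a coordinate by $CA^p$ under either distribution. This constant $C$ is also independent of $C_1$. So (15) applies to $F_p(x)$ with $\Sigma=Cn^2/(C_1k)$.

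An upward deviation of $\epsilon n$ under $\alpha$ has probability at most $C/(C_1L)$. A downward deviation of $\epsilon n$ under $\beta$ has probability at most $e^{-C_1L/(2C)}$. Since $L\le\sqrt n$, the probability of leaving $\mathcal X$ is at most $\delta/2$. For large $C_1$, the distributions are separated with $t=(m_1+\epsilon)n$. ∎

### C.4 Analyzing the relative entropy

**Proof of Lemma 7.** Put $Y=g+U$. Its density with respect to the standard Gaussian measure is
$$Z(y)=\mathbf E\,e^{\langle y,U\rangle-\|U\|_2^2/2}.$$
The function $\log Z$ is smooth and convex, and $\nabla\log Z(y)=\mathbf E[U\mid Y=y]$. We first bound the relative Fisher information $I=\mathbf E\|\nabla\log Z(Y)\|_2^2$.

A $\mathrm{Poisson}(\rho)$ variable $N$ satisfies $\mathbf E[Nf(N)]=\rho\,\mathbf Ef(N+1)$. Combining this identity with the Gaussian shift formula gives, for bounded measurable $f$,
$$\mathbf E[Uf(Y)]=\sum_u\mu(u)\,u\,\mathbf Ef(Y+u)=\mathbf E[\Xi f(Y)],$$
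where
$$\Xi=\sum_u\mu(u)\,u\,e^{\langle g,u\rangle-\|u\|_2^2/2}.$$
Thus $\mathbf E[U\mid Y]=\mathbf E[\Xi\mid Y]$. By Jensen's inequality,
$$I\le\mathbf E\|\Xi\|_2^2=\sum_{u,u'}\mu(u)\mu(u')\langle u,u'\rangle e^{\langle u,u'\rangle}.$$

It remains to show that $\mathrm{KL}(g\|Y)\le I$. We use a transport argument in the style of [OV00].

The Gaussian logarithmic Sobolev inequality [Gro75] states that $\mathrm{KL}(Y\|g)\le I/2$. Talagrand's inequality [Tal96] provides a coupling of $Y$ with a standard Gaussian $g^*$ such that
$$\mathbf E\|Y-g^*\|_2^2\le2\,\mathrm{KL}(Y\|g)\le I.$$
By convexity,
$$-\log Z(g^*)\le-\log Z(Y)+\langle\nabla\log Z(Y),\,Y-g^*\rangle.$$
Taking expectations and applying Cauchy–Schwarz, we conclude that
$$\mathrm{KL}(g\|Y)\le-\mathrm{KL}(Y\|g)+\sqrt I\cdot\sqrt I\le I.\qquad ∎$$
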